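\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bn}{{\mathbf n}}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\lo}{lo}
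\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Linear Forms in Logarithms]{Linear Forms in Logarithms and Approximation to Fractional Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that an algebraic number cannot be very close to $1$ if enough of its
fractional powers can be approximated, at all places at once, by elements of a
fixed number field. From this we obtain lower bounds for linear forms in the
logarithms of $n$ algebraic integers in which the constant is polynomial in $n$,
rather than exponential. For rational integers it is $140(n+4)^{3}$. For
$S$-units it is the $S$-regulator times a polynomial in the rank and the degree.
For arbitrary algebraic numbers, Matveev's factor $30^{n}$ becomes $e^{n}$.
\end{abstract}

\maketitle

\section{Introduction}

Voutier \cite{Vout} extended Thue's Fundamentaltheorem, obtaining explicit
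irrationality measures for numbers formed from a fractional power
$(\eta/\sigma(\eta))^{m/n}$. As is usual with the hypergeometric method, the
constants are good, but $\eta/\sigma(\eta)$ must be close to $1$. Without such a
hypothesis, explicit work on irrationality measures, Thue equations and unit
equations rests on Baker's lower bounds for $|z-1|$, where
$z=\alpha_{1}^{b_{1}}\cdots\alpha_{n}^{b_{n}}\neq1$.

The constant in these bounds grows quickly with $n$. In the theorem of Baker and
W\"ustholz \cite{BW} it is roughly $n^{2n}$. Matveev \cite{Mat} reduced it to a
single exponential, and his estimate remains the standard one. For a real field of
degree $d$ it reads
\begin{equation}
\label{eq:matveev}
\log|z-1|>-1.4\cdot30^{n+3}n^{4.5}d^{2}(1+\log d)(1+\log B)A_{1}\cdots A_{n},
\end{equation}
where $B=\max|b_{i}|$ and $A_{i}\geq\max\{dh(\alpha_{i}),|\log\alpha_{i}|,0.16\}$.

Here we show that no exponential factor is needed when the $\alpha_{i}$ are
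algebraic integers of bounded degree. For example, if $a_{1},\ldots,a_{n}\geq2$
are rational integers and $a_{1}^{b_{1}}\cdots a_{n}^{b_{n}}\neq1$, then
\begin{equation}
\label{eq:integers}
\log\left|a_{1}^{b_{1}}\cdots a_{n}^{b_{n}}-1\right|
>-140(n+4)^{3}(6+\log B)\prod_{i=1}^{n}\frac{a_{i}\log a_{i}}{a_{i}-1}.
\end{equation}
For distinct $a_{i}$, the factors $a_{i}/(a_{i}-1)$ contribute at most $n+1$. We
also bound the solutions of unit equations by the regulator times a polynomial in
the degree. The gain is visible for small $n$ too. For three arbitrary rational
numbers our constant is about $7\cdot10^{4}$, against $1.4\cdot10^{11}$ in
(\ref{eq:matveev}), with $6+\log B$ in place of $1+\log B$.

The proof is in the tradition of Thue, in that it uses approximations to
fractional powers $z^{t}$. Our auxiliary polynomial has one variable for $z$ and
one for each of a very large number of exponents $t$. It has no variables for the
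$\alpha_{i}$. These enter only at the end, through a volume computation that
supplies the approximations, and this is why $n$ costs so little.

Several ideas come from earlier work. Bombieri \cite{Bom} obtained effective
results on the multiplicative group from the Thue--Siegel principle for roots of
high order; see also \cite{CDT}. The closest work is that of Pasten \cite{Pas} on
the $abc$ problem, which builds on that of Zhang \cite{Zha}. It uses several
approximations to powers $z^{t}$, found by the box principle, and a determinant
whose monomials lie in a thin slab. We adopt both ideas. Interpolation determinants
are due to Laurent \cite{Lau}, and the use of binomial polynomials to save a
logarithm is due to Fel'dman \cite{Fel}. Our non-vanishing lemma is a form of
Dyson's lemma. Positivity was used for such lemmas by Esnault and Viehweg
\cite{EV}, and semistability was brought into the subject by Faltings and
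W\"ustholz \cite{FW}. What we add is a determinant whose main terms cancel exactly,
so that using $M$ approximations costs only about $\frac12\log M$.

Effective forms of Vojta's conjecture, and so of Roth's theorem and the $abc$
conjecture, have just been announced \cite{OAI}. We make no use of them. The lower
bound for $\log|z-1|$ that the $abc$ inequality gives is linear in $B$ rather than
logarithmic, so it does not contain (\ref{eq:matveev}) or (\ref{eq:integers}).

\section{Notation}

Throughout, $\bK\subset\bC$ is a number field of degree $d$. We put $\delta=1$ if
$\bK\subset\bR$ and $\delta=2$ otherwise.

For each place $w$ of $\bK$, we let $\|\cdot\|_{w}$ be the usual normalised
absolute value (the square of the modulus at a complex place). Thus
$\prod_{w}\|x\|_{w}=1$ for $x\in\bK^{*}$, and the absolute logarithmic height is
given by $dh(x)=\sum_{w}\log^{+}\|x\|_{w}$. We write $v$ for the place defined by
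the inclusion $\bK\subset\bC$, so that $\|x\|_{v}=|x|^{\delta}$. We shall use
Liouville's inequality in the form
\begin{equation}
\label{eq:liouville}
\log|z-1|\geq-d\log2-dh(z)\qquad(z\in\bK,\ z\neq1).
\end{equation}

A \emph{box} is a family of real numbers $(\tau_{w})_{w}$, almost all zero, and its
\emph{size} is $\sum_{w}\tau_{w}$. Given a box, $z\in\bK^{*}$ and a positive
integer $N$, an \emph{approximation} is a pair $(t,y)$ with
$t\in\{0,1/N,\ldots,(N-1)/N\}$, $y\in\bK^{*}$ and
\begin{equation}
\label{eq:approx}
\|y\|_{w}\leq e^{\tau_{w}}\|z\|_{w}^{t}\quad\mbox{for every place $w$.}
\end{equation}

Lastly, for $\tau\geq0$ we put
$$
F(\tau)=C_{\delta}\,d\,(\tau+2+\delta)\bigl(\tau+d\log(200d)\bigr),
\qquad C_{1}=70,\quad C_{2}=180.
$$

\section{Results}

\begin{prop}
\label{prop:main}
Let $z\in\bK^{*}$ with $z\neq1$, and let $\tau\geq0$ and $\Omega\geq1$. Suppose
that for every positive integer $N$ there is a box, of size $\sigma\leq\tau$, for
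which one of the following holds.

\noindent
{\rm (i)} At least $Ne^{\sigma}/\Omega$ different values of $t$ occur in
approximations $(t,y)$.

\noindent
{\rm (ii)} There are at least $d\log(ed)\,Ne^{\sigma}/\Omega$ approximations.

\noindent
Then
\begin{equation}
\label{eq:main}
\log|z-1|>-F(\tau)\,\Omega\left(6+\log\max\left\{d,\frac{dh(z)}{\Omega}\right\}\right).
\end{equation}
\end{prop}

Our two theorems come from the two parts of this Proposition.

\begin{thm}
\label{thm:logs}
Let $\alpha_{1},\ldots,\alpha_{n}\in\bK^{*}$ and $b_{1},\ldots,b_{n}\in\bZ$ be such
that $z=\alpha_{1}^{b_{1}}\cdots\alpha_{n}^{b_{n}}\neq1$. Put
$H_{i}=dh(\alpha_{i})$ and $B=\max|b_{i}|$, and let $A_{i}\geq\max\{1,H_{i}\}$.

\noindent
{\rm (i)} Inequality $(\ref{eq:main})$ holds with
$$
\tau=n\quad\mbox{and}\quad\Omega=e^{n}A_{1}\cdots A_{n}.
$$

\noindent
{\rm (ii)} Let $0\leq k\leq n$ and let $\cS$ be a set of $\nu\geq1$ places. For
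each $i>k$, suppose that $\|\alpha_{i}\|_{w}\leq1$ for all $w\notin\cS$ and that
$A_{i}\geq H_{i}/(1-e^{-H_{i}})$, this quotient being read as $1$ if $H_{i}=0$.
Then $(\ref{eq:main})$ holds with
$$
\tau=n+\nu\quad\mbox{and}\quad
\Omega=2e^{k}\,\frac{(n-k+\nu)^{\nu}}{\nu!}\,A_{1}\cdots A_{n}.
$$

In both cases we also have $\log|z-1|>-F(\tau)\,\Omega\,(6+\log B)$.
\end{thm}

\begin{rem}
If the $\alpha_{i}$ are algebraic integers, we can take $k=0$ and let $\cS$ be the
set of archimedean places. The coefficient of $A_{1}\cdots A_{n}(6+\log B)$ is then
$O_{d}(n^{d+2})$.
\end{rem}

\begin{thm}
\label{thm:units}
Let $\cS$ be a set of $n+1\geq2$ places of $\bK$ containing the archimedean ones,
and let $R_{\cS}$ be the $\cS$-regulator. Let $z=\gamma u\neq1$, where
$\gamma\in\bK^{*}$ and $u$ is an $\cS$-unit, and let
$A\geq\max\{1,dh(\gamma)\}$. Then $(\ref{eq:main})$ holds with $\tau=n+1$ and any
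$$
\Omega\geq\max\left\{1,\;e^{2}\sqrt{n}\,d\log(ed)\,R_{\cS}A\right\}.
$$
\end{thm}

We give two corollaries. The first concerns $\bK=\bQ$. It includes an irrationality
measure for roots which needs no hypothesis of closeness to $1$.

\begin{cor}
\label{cor:rational}
Let $a_{1},\ldots,a_{n}\geq2$ be integers.

\noindent
{\rm (i)} Inequality $(\ref{eq:integers})$ holds whenever
$a_{1}^{b_{1}}\cdots a_{n}^{b_{n}}\neq1$.

\noindent
{\rm (ii)} Let $r,m_{1},\ldots,m_{n}$ be integers with $0\leq m_{i}<r$, and suppose
that $\xi=a_{1}^{m_{1}/r}\cdots a_{n}^{m_{n}/r}$ is irrational. For all positive
integers $x$ and $y$, we have $|\xi-x/y|>\max\{x,y,3\}^{-\kappa}$, where
$$
\kappa=400(n+5)^{3}(6+\log r)\prod_{i=1}^{n}\frac{a_{i}\log a_{i}}{a_{i}-1}.
$$
\end{cor}

\begin{cor}
\label{cor:unit-eq}
Let $R_{\bK}$ be the regulator of $\bK$, let $a,b\in\bK^{*}$ and put
$A=\max\{1,dh(a),dh(b)\}$. If $x$ and $y$ are units of $\bK$ with $ax+by=1$, then
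$$
\max\{h(x),h(y)\}\leq C\,d^{9/2}(\log2d)^{3}\max\{1,R_{\bK}\}\,A,
$$
where $C$ is an effectively computable absolute constant.
\end{cor}

\begin{rem}
In the bound of Gy\H{o}ry and Yu \cite{GY}, the factor depending on the degree is
of the form $d^{O(d)}$.
\end{rem}

\begin{rem}
We have not been able to remove the factor $e^{n}$ for arbitrary $\alpha_{i}$. Nor
does the method replace the product of the heights by their sum.
\end{rem}

\section{Preliminary Lemmas}
\label{sec:prelim}

In this section and in \S\ref{sec:construct} we fix integers $P\geq2$, $L\geq1$,
$q\geq1$ and $N\geq M\geq J$, where $J=P+L-1$. We put $m=LM$ and, for $0\leq j<m$,
$$
p_{j}=\min\{P,\max\{0,j-L+1\}\},\qquad s_{j}=(P-p_{j})/q.
$$
Thus $s_{j}>0$ exactly when $j<J$. Let
\begin{equation}
\label{eq:ST}
S=\sum_{j}s_{j}=\frac{P(P+2L-1)}{2q},\qquad
T=\sum_{j}p_{j}s_{j}=\frac{P^{3}-P}{6q}.
\end{equation}
The largest value of $s_{j}$ is taken $L$ times, so $s_{j}\leq S/L$ for all $j$.
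We assume that
\begin{equation}
\label{eq:margin}
S\leq m/N.
\end{equation}
We also fix distinct multiples $t_{1},\ldots,t_{M}$ of $1/N$ in $[0,1)$, a number
$z\in\bC^{*}$ which is not a root of unity, and $y\in(\bC^{*})^{M}$.

We use variables $Z$, $Y_{i}$ and $X_{il}$, where $1\leq i\leq M$ and $0\leq l<L$.
We give $Z$ weight $1$, and $Y_{i}$ and $X_{il}$ weight $t_{i}$. For a non-zero
Laurent polynomial $G$, let $\hi G$ and $\lo G$ be the largest and smallest weights
of its monomials. Its \emph{width} is $\wid G=\hi G-\lo G$. All three quantities
are additive under multiplication. For $0\leq j<J$, define the $m$-vector
$$
e_{j}(Y)=\left(\binom{j}{l}Y_{i}^{j}\right)_{i,l}.
$$

Let $f$ be a non-zero linear form in the $X_{il}$ with coefficients in
$\bC[Z^{\pm1}]$. As the $t_{i}$ are distinct modulo $1$, the terms of $f$ of
largest weight add up to $Z^{x}\sum_{l}c_{l}X_{il}$ for a single $i$. We call
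$\sum_{l}c_{l}X_{il}$ the \emph{top} of $f$. The \emph{bottom} of $f$ is defined in
the same way from the terms of smallest weight.

\begin{lem}
\label{lem:basis}
Let $\cV$ be an $r$-dimensional $\bC(Z)$-space of linear forms in the $X_{il}$. The
module of elements of $\cV$ with coefficients in $\bC[Z^{\pm1}]$ has a basis
$f_{1},\ldots,f_{r}$ with linearly independent tops and linearly independent
bottoms. If $\cJ$ is the set of $j<J$ such that $f_{a}(z^{j},e_{j}(y))=0$ for all
$a$, then
$$
\sum_{a=1}^{r}\wid f_{a}+\sum_{j\notin\cJ}s_{j}\geq\frac{rS}{m}.
$$
\end{lem}

\begin{proof}
The module is free of rank $r$. Widths are multiples of $1/N$, so there is a basis
of least total width. If its tops were dependent, there would be a relation among
tops having the same index $i$. Let $f_{1}$ be a widest basis element occurring in
this relation. By subtracting from $f_{1}$ constant multiples of
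$Z^{\hi f_{1}-\hi f_{a}}f_{a}$, for the other $f_{a}$ that occur, we can lower
$\hi f_{1}$ without lowering $\lo f_{1}$. This contradicts minimality. The same
argument applies to the bottoms.

By (\ref{eq:margin}), a non-zero width is at least $S/m$. So if $r_{0}$ of the
$f_{a}$ have width zero, it is enough to show that
$\sum_{j\notin\cJ}s_{j}\geq r_{0}S/m$, and we may suppose that $r_{0}>0$.

A form of width zero is $Z^{x}\sum_{l}c_{l}X_{il}$, and its value at
$(z^{j},e_{j}(y))$ is $z^{jx}y_{i}^{j}\sum_{l}c_{l}\binom{j}{l}$. The last sum is a
polynomial in $j$ of degree less than $L$ which vanishes on $\cJ$. Hence $|\cJ|<L$
and $r_{0}\leq M(L-|\cJ|)$. Since $s_{j}\leq S/L$, we obtain
$r_{0}S/m\leq S-|\cJ|S/L\leq\sum_{j\notin\cJ}s_{j}$.
\end{proof}

Now let $D$ be a positive integer and put $W=\lfloor DS/m\rfloor+J+1$. The letters
$\bn$ and $\bk$ denote $m$-tuples of non-negative integers with sum $D$. We write
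$\bk=(k_{0},\ldots,k_{m-1})$, and $t\cdot\bn$ for the weight of $X^{\bn}$. Let
$\cP$ be the $\bZ$-module spanned by the monomials
\begin{equation}
\label{eq:columns}
Z^{x}X^{\bn}\qquad(x\in\bZ,\ 0\leq x+t\cdot\bn<W).
\end{equation}

Let $\bF$ be a field of characteristic zero, $\zeta\in\bF^{*}$,
$0\neq\mathbf e\in\bF^{m}$ and $s>0$. Choose a basis
$\mathbf b_{0}=\mathbf e,\mathbf b_{1},\ldots,\mathbf b_{m-1}$ of $\bF^{m}$, and
for $G\in\cP$ write
\begin{equation}
\label{eq:expand}
G(Z,u_{0}\mathbf b_{0}+\cdots+u_{m-1}\mathbf b_{m-1})=\sum_{\bk}G_{\bk}(Z)u^{\bk}.
\end{equation}
The \emph{functionals of slope $s$ at $(\zeta,\mathbf e)$} are
\begin{equation}
\label{eq:rows}
G\mapsto(\partial_{a}G_{\bk})(\zeta)\qquad(0\leq a<sk_{0}),
\qquad\mbox{where }\partial_{a}=\frac{1}{a!}\frac{d^{a}}{dZ^{a}}.
\end{equation}

The next lemma is our form of Dyson's lemma.

\begin{lem}
\label{lem:indep}
The functionals of slope $s_{j}$ at $(z^{j},e_{j}(y))$, taken for all $0\leq j<J$
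together, are linearly independent on $\cP\otimes\bC$.
\end{lem}

\begin{proof}
Let $\psi:\Gamma\to\bP^{1}$ be the Galois cover by the smooth projective curve
whose function field is generated over $\bC(Z)$ by $Z^{1/N}$ and the
$(Z-z^{j})^{1/q}$. We divide all degrees on $\Gamma$ by $\deg\psi$.

Let $\cE_{0}$ be the vector bundle on $\Gamma$ whose sections are the linear forms
$f=\sum f_{il}X_{il}$ such that $Z^{t_{i}}f_{il}$ is regular above $0$ and
$\infty$, and $f_{il}$ is regular elsewhere. It has degree $0$. Let
$\cE\subset\cE_{0}$ be defined by the further conditions that
$(Z-z^{j})^{-s_{j}}f(e_{j}(y))$ be regular above $z^{j}$, for $j<J$. Then $\cE$ has
rank $m$ and degree $-S$. (It is the pull-back of a parabolic bundle in the sense
of \cite{MS}.)

We claim that $\cE$ is semistable. Its maximal destabilising subbundle $\cE'$ is
unique, and hence Galois invariant. So the generic fibre of $\cE'$ is spanned by a
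space $\cV$ as in Lemma~\ref{lem:basis}. Take the basis $f_{1},\ldots,f_{r}$ given
there, and let $\cE_{0}'$ be the subbundle of $\cE_{0}$ with the same generic
fibre. Above $\bC^{*}$, the $f_{a}$ form a local basis of $\cE_{0}'$. Above $0$ the
$Z^{-\lo f_{a}}f_{a}$ do so, and above $\infty$ the $Z^{-\hi f_{a}}f_{a}$ do so,
because the bottoms and the tops are independent. Hence
$\deg\cE_{0}'=-\sum\wid f_{a}$. For $j\notin\cJ$, the map $f\mapsto f(e_{j}(y))$
from $\cE_{0}'$ to $\cO_{\Gamma}$ is surjective above $z^{j}$, so the condition
there lowers the degree by $s_{j}$. Lemma~\ref{lem:basis} now gives
$\deg\cE'\leq-rS/m$, which proves the claim.

In characteristic zero, the symmetric powers of a semistable bundle on a smooth
projective curve are semistable \cite[Corollary~3.2.10]{HL}. So
${\rm Sym}^{D}\cE$ is semistable, of slope $-DS/m$.

Let $\cG$ be the bundle on $\bP^{1}$ generated by the $X^{\bn}$ over $\bC^{*}$, by
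the $Z^{\lceil-t\cdot\bn\rceil}X^{\bn}$ at $0$ and by the
$Z^{W-1+\lceil-t\cdot\bn\rceil}X^{\bn}$ at $\infty$. Then
$H^{0}(\cG)=\cP\otimes\bC$. Let $\cF\subset\cG$ be the subsheaf on which our
functionals vanish. They are coordinates on $\cG/\cF$, so it suffices to prove that
$H^{1}(\cF)=0$.

Otherwise, Serre duality gives a non-zero map $\cF\to\cO(-2)$. In the coordinates
of (\ref{eq:expand}), $\cF$ is generated at $z^{j}$ by the
$(Z-z^{j})^{\lceil s_{j}k_{0}\rceil}u^{\bk}$, while ${\rm Sym}^{D}\cE$ is generated
above $z^{j}$ by the $(Z-z^{j})^{s_{j}k_{0}}u^{\bk}$. Above $0$ and $\infty$, the
latter is generated by the $Z^{-t\cdot\bn}X^{\bn}$. Therefore
$$
{\rm Sym}^{D}\cE\otimes\psi^{*}\cO\Bigl((W-1)[\infty]-[0]-\sum_{j<J}[z^{j}]\Bigr)
\subset\psi^{*}\cF,
$$
and the two sides have the same rank. The left side is semistable of slope
$W-2-J-DS/m>-2$. It therefore has no non-zero map to $\psi^{*}\cO(-2)$, which is a
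contradiction.
\end{proof}

Let $\rho=\binom{D+m-1}{m-1}$ be the number of tuples $\bk$, and put
$$
U=\frac{\rho D^{2}}{m(m+1)}.
$$
Until the end of Section~\ref{sec:prop}, the symbols $O$ and $o$ refer to
$D\to\infty$ with everything else fixed. In particular $\rho D\log D=o(U)$. The
moments of a simplex are
\begin{equation}
\label{eq:moments}
\sum_{\bk}k_{0}=\frac{\rho D}{m},\qquad
\sum_{\bk}k_{0}^{2}=2U+o(U),\qquad
\sum_{\bk}k_{0}k_{1}=U+o(U).
\end{equation}
We put
$$
R(s)=\sum_{\bk}\lceil sk_{0}\rceil,\qquad
Q(s)=\sum_{\bk}\lceil sk_{0}\rceil k_{1},\qquad
E(s)=\sum_{\bk}\lceil sk_{0}\rceil(k_{0}-k_{1}).
$$
Thus $R(s)=s\rho D/m+O(\rho)$ and $E(s)=sU+o(U)$.

Take the exterior product of the $R(s)$ functionals (\ref{eq:rows}), in a fixed
order, and divide it by $\det(\mathbf b_{0},\ldots,\mathbf b_{m-1})^{Q(s)}$. We
call the result $\omega_{s}(\zeta,\mathbf e)$. It has one coordinate,
$\omega_{s}(\zeta,\mathbf e)_{\cC}$, for each set $\cC$ of $R(s)$ monomials
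(\ref{eq:columns}).

\begin{lem}
\label{lem:omega}
The element $\omega_{s}(\zeta,\mathbf e)$ does not depend on
$\mathbf b_{1},\ldots,\mathbf b_{m-1}$. Its coordinates are polynomials in
$\zeta^{\pm1}$ and $\mathbf e$ with integer coefficients, and they are homogeneous
of degree $E(s)$ in $\mathbf e$.
\end{lem}

\begin{proof}
Adding multiples of $\mathbf e$ to the other basis vectors adds to $G_{\bk}$ a
combination of the $G_{\bk'}$ with $k_{0}'>k_{0}$. This does not change the
exterior product. If we transform $\mathbf b_{1},\ldots,\mathbf b_{m-1}$ by
$g\in{\rm GL}_{m-1}$, then the functionals with given $k_{0}$ and $a$ are
transformed by ${\rm Sym}^{D-k_{0}}g$, so the exterior product is multiplied by
$(\det g)^{Q(s)}$. This proves the first assertion.

Now take for $\mathbf b_{1},\ldots,\mathbf b_{m-1}$ all but one of the standard
basis vectors. We see that each coordinate is an integer polynomial divided by a
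power of the omitted component of $\mathbf e$, and that it has degree $E(s)$. Since
$m\geq2$ and we may omit any component, there is in fact no denominator.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}
\label{sec:prop}

\subsection{Construction of the polynomials}
\label{sec:construct}

For $\Phi\in\bZ[Z^{\pm1},Y_{1},\ldots,Y_{M}]$, let $|\Phi|_{1}$ be the sum of the
absolute values of its coefficients. The \emph{order} of $\Phi$ is the least value
of $qa+c_{1}+\cdots+c_{M}$ over the terms $(Z-1)^{a}\prod(Y_{i}-1)^{c_{i}}$ that
occur in its Taylor expansion. We put $\beta=\sum_{l<L}\binom{J-1}{l}$ and
$$
\chi=\tfrac12\log M+\log\beta+1+\frac1m+s_{0}\bigl(\log(m+1)+0.7\bigr).
$$

The following polynomials play the part of the hypergeometric polynomials in
Thue's method.

\begin{lem}
\label{lem:Phi}
For each $D$ there is a $\Phi\in\bZ[Z^{\pm1},Y_{1},\ldots,Y_{M}]$ with
$\Phi(z,y)\neq0$ such that, as $D\to\infty$,

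\noindent
{\rm (a)} $\Phi$ is homogeneous in $Y$, of degree at most $(T+(L-1)S)U+o(U)$;

\noindent
{\rm (b)} $\Phi$ has order at least $TU+o(U)$;

\noindent
{\rm (c)} $\wid\Phi\leq JSU/(2N)+o(U)$;

\noindent
{\rm (d)} $\log|\Phi|_{1}\leq\bigl(\chi+J/(2N)\bigr)SU+o(U)$.
\end{lem}

\begin{proof}
Write $R_{j}$, $Q_{j}$, $E_{j}$ for $R(s_{j})$, $Q(s_{j})$, $E(s_{j})$, and put
$R=\sum R_{j}$ and $Q=\sum Q_{j}$. By Lemmas~\ref{lem:indep} and \ref{lem:omega},
$$
\omega=\bigwedge_{j<J}\omega_{s_{j}}\left(Z^{j},e_{j}(Y)\right)
$$
has a coordinate $\Delta\in\bZ[Z^{\pm1},Y]$ with $\Delta(z,y)\neq0$.

\vspace{1.0mm}

\noindent
\underline{Definition of $\Phi$.}
The $e_{j}(Y)$ are linearly independent over $\bQ(Y)$, as one sees from their
components with $l=0$, since $M\geq J$. Extend them to a basis $\cB$ whose $j$-th
member is $e_{j}(Y)$. By Lemma~\ref{lem:omega}, we can use $\cB$, suitably
reordered, to compute every factor of $\omega$. Let $G_{\bk}$ now refer to $\cB$.

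The functionals belonging to a given $\bk$ are the Hermite interpolation data of
$G_{\bk}$ at the nodes $Z^{j}$, taken with multiplicities
$\lceil s_{j}k_{j}\rceil$. There are $r(\bk)=\sum_{j}\lceil s_{j}k_{j}\rceil$ nodes
in all. For $a<r(\bk)$, let $\nabla_{\bk,a}(G)$ be the divided difference of
$G_{\bk}$ at the first $a+1$ of them. The formula for the confluent Vandermonde
determinant gives
\begin{equation}
\label{eq:factor}
\omega=\pm V(Z)\,(\det\cB)^{-Q}\bigwedge_{\bk}\bigwedge_{a<r(\bk)}\nabla_{\bk,a},
\qquad V(Z)=\prod_{j<j'}\left(Z^{j'}-Z^{j}\right)^{v_{jj'}},
\end{equation}
where, by (\ref{eq:moments}),
$$
v_{jj'}=\sum_{\bk}\lceil s_{j}k_{j}\rceil\lceil s_{j'}k_{j'}\rceil=s_{j}s_{j'}U+o(U).
$$
A divided difference of a Laurent polynomial is a Laurent polynomial in the nodes.
So $V$ divides $\Delta$ in $\bQ(Y)[Z^{\pm1}]$. Since $V$ is monic,
$\Phi=\Delta/V$ lies in $\bZ[Z^{\pm1},Y]$. Clearly $\Phi(z,y)\neq0$.

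\vspace{1.0mm}

\noindent
\underline{Proof of (a).}
By Lemma~\ref{lem:omega}, $\Phi$ is homogeneous in $Y$ of degree $\sum jE_{j}$. Now
use $j\leq p_{j}+L-1$ and $E_{j}=s_{j}U+o(U)$.

\vspace{1.0mm}

\noindent
\underline{Proof of (b).}
Substitute $Z=1+\pi^{q}\zeta$ and $Y_{i}=1+\pi\eta_{i}$, where $\pi$, $\zeta$ and
the $\eta_{i}$ are indeterminates. The order of $\Phi$ is then its valuation in the
ring $\cO=\bQ(\zeta,\eta)[[\pi]]$.

For $j<J$, put $g_{j}=\sum_{c\leq j}(-1)^{j-c}\binom{j}{c}e_{c}(Y)$. Its components
are $\binom{j}{l}Y_{i}^{l}(Y_{i}-1)^{j-l}$, so $g_{j}=\pi^{p_{j}}f_{j}$ with
$f_{j}\in\cO^{m}$. Modulo $\pi$, the vector $f_{j}$ is supported on the components
with $l=\min\{j,L-1\}$, where it is a non-zero multiple of
$(\eta_{i}^{p_{j}})_{i}$. These reductions are linearly independent. We can
therefore extend $f_{0},\ldots,f_{J-1}$ to a basis $f_{0},\ldots,f_{m-1}$ of
$\cO^{m}$. We apply (\ref{eq:factor}) with
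$$
\cB=\left(e_{0}(Y),\ldots,e_{J-1}(Y),\pi^{P}f_{J},\ldots,\pi^{P}f_{m-1}\right).
$$
This basis differs from $(\pi^{p_{j}}f_{j})_{j<m}$ by a unitriangular integer
matrix. So $\det\cB$ has valuation $p=\sum_{j<m}p_{j}$. Moreover, if $G_{\bk}'$
denotes the coefficients (\ref{eq:expand}) in the basis $(f_{j})$, then each
$G_{\bk}$ is an integer combination of the $\pi^{p(\bk')}G_{\bk'}'$, where
$p(\bk)=\sum_{j}p_{j}k_{j}$.

The divided difference of a Laurent polynomial $\phi$ at
$1+x_{0},\ldots,1+x_{a}$, with all $x_{c}\in\pi^{q}\cO$, is
$\sum_{a'\geq a}h_{a'-a}(x_{0},\ldots,x_{a})(\partial_{a'}\phi)(1)$. Here $h_{c}$
is the complete symmetric polynomial of degree $c$. Hence $\pi^{qa}\nabla_{\bk,a}$
is a convergent $\cO$-linear combination of the functionals
$$
G\mapsto\pi^{p(\bk')+qa'}(\partial_{a'}G_{\bk'}')(1),
$$
and $(\partial_{a'}G_{\bk'}')(1)\in\cO$ for $G\in\cP$. So the exterior product of
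the $R$ functionals $\pi^{qa}\nabla_{\bk,a}$ has valuation at least the sum of the
$R$ smallest members of the family $\bigl(p(\bk')+qa'\bigr)_{\bk',\,a'\geq0}$.

The $s_{j}$ were chosen so that
$$
p(\bk)+qa=PD+q\Bigl(a-\sum_{j}s_{j}k_{j}\Bigr).
$$
Thus our $R$ pairs $(\bk,a)$, those with $a<r(\bk)$, include every pair for which
this number is less than $PD$. They include at most $J\rho$ other pairs, and for
these it is less than $PD+qJ$. So the sum over our pairs exceeds the least possible
sum by at most $qJ^{2}\rho$. By (\ref{eq:factor}), the valuation of $\Phi$ is at
least
$$
\sum_{\bk}r(\bk)p(\bk)-pQ-qJ^{2}\rho.
$$
By symmetry, $\sum_{\bk}\lceil s_{j}k_{j}\rceil p(\bk)=p_{j}E_{j}+pQ_{j}$. So this
lower bound is $\sum_{j}p_{j}E_{j}-qJ^{2}\rho=TU+o(U)$.

\vspace{1.0mm}

\noindent
\underline{Proof of (c).}
The vector $e_{j}(Y)$ is the image of $e_{j}(1)$ under the diagonal matrix with
entries $Y_{i}^{j}$. Apply this matrix to a whole basis, and recall that
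$\partial_{a}Z^{x}=\binom{x}{a}Z^{x-a}$. Laplace expansion then shows that, up to a
monomial factor,
\begin{equation}
\label{eq:laplace}
\Delta=\sum\pm\prod_{j<J}\Bigl(\omega_{s_{j}}(1,e_{j}(1))_{\cC_{j}}
\prod_{Z^{x}X^{\bn}\in\cC_{j}}\left(Z^{x}Y^{\bn}\right)^{j}\Bigr).
\end{equation}
The sum is over the partitions of a fixed set of $R$ monomials (\ref{eq:columns})
into sets $\cC_{j}$ of size $R_{j}$, and $Y^{\bn}$ is obtained from $X^{\bn}$ by
putting $X_{il}=Y_{i}$.

For each integer $c$ with $0\leq c<W$, exactly $\rho$ of the monomials
(\ref{eq:columns}) have weight in $[c,c+1)$. So the total weight of any $r$ of them
lies between $r^{2}/(2\rho)-r$ and $rW-r^{2}/(2\rho)+r$. This interval has length
$r(\rho W-r)/\rho+2r$. The weight of a term of (\ref{eq:laplace}) is the sum, over
$1\leq c<J$, of the total weight of $\bigcup_{j\geq c}\cC_{j}$. Put
$$
\Theta=\sum_{j<j'}(j'-j)s_{j}s_{j'}
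=\sum_{c=1}^{J-1}\Bigl(\sum_{j<c}s_{j}\Bigr)\Bigl(\sum_{j\geq c}s_{j}\Bigr).
$$
Since $R_{j}=s_{j}\rho D/m+O(\rho)$ and $\rho W=S\rho D/m+O(\rho)$, we obtain
$$
\wid\Delta\leq\Theta\frac{\rho D^{2}}{m^{2}}+o(U)=\left(1+\frac1m\right)\Theta U+o(U).
$$
On the other hand, $\wid V=\sum(j'-j)v_{jj'}=\Theta U+o(U)$. The main terms cancel,
leaving $\wid\Phi\leq\Theta U/m+o(U)$. Finally,
$\Theta/m\leq JS^{2}/(2m)\leq JS/(2N)$ by (\ref{eq:margin}).

\vspace{1.0mm}

\noindent
\underline{Proof of (d).}
The Euclidean norm of $e_{j}(1)$ is at most $\beta\sqrt{M}$. By
Lemma~\ref{lem:omega}, at the cost of a factor $(\beta\sqrt{M})^{E_{j}}$ we can
replace it by a unit vector and compute $\omega_{s_{j}}$ with a unitary basis.

The value of the functional (\ref{eq:rows}) on $Z^{x}X^{\bn}$ is then
$\binom{x}{a}$ times the coefficient of $u^{\bk}$ in $X^{\bn}$. This coefficient
has modulus at most $(\bn!/\bk!)^{1/2}$, because the inner product for which the
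$X^{\bn}/\sqrt{\bn!}$ are orthonormal is unitarily invariant. For large $D$ we have
$|x|\leq D$, so Cauchy's inequality on a circle of radius $1/(m+1)$ gives
$\left|\binom{x}{a}\right|\leq e^{D/m}(m+1)^{a}$.

Now expand all the determinants in (\ref{eq:laplace}). This gives $R!=e^{o(U)}$
terms. In each of them a given $\bn$ occurs at most $W$ times, so
$$
\sum\log\bn!\leq W\sum_{\bk}\log\bk!=\frac{SD}{m}\sum_{\bk}\log\bk!+o(U).
$$
The sum of $\log\bk!$ over all the functionals is at least
$S\sum_{\bk}k_{0}\log\bk!$, which by symmetry equals
$(SD/m)\sum_{\bk}\log\bk!$. So the factorials contribute at most $e^{o(U)}$. By
(\ref{eq:moments}), the logarithm of the contribution of the binomial coefficients
is at most
$$
\sum_{j}\sum_{\bk}\sum_{a<s_{j}k_{0}}\left(\frac{D}{m}+a\log(m+1)\right)
=\sum_{j}\left(s_{j}\Bigl(1+\frac1m\Bigr)+s_{j}^{2}\log(m+1)\right)U+o(U).
$$
As $s_{j}\leq s_{0}$, it follows that
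$\log|\Delta|_{1}\leq(\chi-0.7s_{0})SU+o(U)$.

On the torus $|Z|=e^{-1}$, $|Y_{i}|=e^{-t_{i}}$, we have
$|\Delta|\leq|\Delta|_{1}e^{-\lo\Delta}$. Since
$-\sum_{c\geq1}\log(1-e^{-c})<0.7$, we also have
$\log|V|\geq-\lo V-0.7s_{0}SU+o(U)$ there. By Cauchy's inequality, every
coefficient of $\Phi$ has modulus at most $\exp(\chi SU+\wid\Phi+o(U))$. By (a) and
(c), $\Phi$ has only $e^{o(U)}$ monomials, and (d) follows.
\end{proof}

\subsection{Choice of parameters and approximations}

We now take the hypotheses of Proposition~\ref{prop:main}. By (\ref{eq:liouville})
we may assume that $z$ is not a root of unity. We may also assume that
$|z-1|\leq1/2$. Let $\Lambda$ be the principal logarithm of $z$, so that
$|\Lambda|\leq2|z-1|$, and put $z^{t}=e^{t\Lambda}$.

Let $(\varepsilon,c_{\delta})$ be $(1/16,17)$ if $\delta=1$ and $(1/6,90)$ if
$\delta=2$. In both cases $(2\varepsilon)^{\delta}\leq1/8$. Put
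$$
\mu=\frac{1}{c_{\delta}\Omega},\quad
h^{*}=\max\left\{1,\frac{h(z)}{\Omega}\right\},\quad
b=6+\log(dh^{*}),\quad
g=\tau+d\log(200d).
$$
We choose
$$
P=\lceil2db\rceil,\qquad L=1+\left\lfloor\frac{P}{3g}\right\rfloor,\qquad
q=\left\lceil\frac{P(P+2L-1)}{2\mu L}\right\rceil,
$$
and then $J=P+L-1$, $N=\lceil Jh^{*}/\mu\rceil$ and $M=\lceil\mu N\rceil$. We have
$N\geq M\geq J$ and $S\leq\mu L\leq m/N$, so (\ref{eq:margin}) holds.

Note that $12\leq P\leq13db/6$, that $L-1\leq P/15$ and that $\mu\leq1/17$. Hence
$P+2L-1\leq1.22P$, and since $L>P/(3g)$,
\begin{equation}
\label{eq:q}
q\leq1.83gP/\mu+1\leq4dbg/\mu.
\end{equation}
Also $M\leq(J+2)h^{*}\leq edbh^{*}$ and $\log b\leq0.1b+1.31$. Therefore
\begin{equation}
\label{eq:sizes}
\log M\leq1.1b-3.69,\qquad s_{0}=\frac{P}{q}\leq\frac{2\mu L}{P}<0.018.
\end{equation}

Take the box $(\tau_{w})$, of size $\sigma\leq\tau$, given for this $N$. To each
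approximation $(t,y)$ we attach the number
$$
\theta=yz^{-t}e^{(\sigma-\tau_{v})/\delta},
$$
which is real if $\delta=1$. By (\ref{eq:approx}) and the product formula,
$1\leq|\theta|\leq\Xi$, where $\Xi=e^{\sigma/\delta}$.

The interval $[-\Xi,\Xi]$ is covered by $\lceil16\Xi\rceil$ intervals of length
$1/8$. The square $[-\Xi,\Xi]^{2}$ is covered by $\lceil6\sqrt2\,\Xi\rceil^{2}$
squares of diameter $1/3$. So in either case the numbers $\theta$ lie in at most
$c_{\delta}e^{\sigma}$ closed discs of radius $\varepsilon$. Moving each centre to
the nearest point of $\{|\lambda|\leq\Xi\}$, we may assume that the centres have
modulus at most $\Xi$.

Under hypothesis (i), one of these discs contains the numbers $\theta$ of
approximations with at least $\mu N$ different values of $t$.

The same is true under hypothesis (ii). To see this, suppose that $k$ approximations
$(t,y_{1}),\ldots,(t,y_{k})$ with the same $t$ fall in one disc. Apply the product
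formula to the Vandermonde determinant of $y_{1},\ldots,y_{k}$, using Hadamard's
inequality at the archimedean places other than $v$ (compare \cite{LM}). We find
that $1\leq k^{dk/2}8^{-k(k-1)/2}$. Thus
$(k-1)\log8\leq d\log k\leq d\log d+k-d$, and so
$k\leq1+d\log d\leq d\log(ed)$, as required.

We have therefore found approximations $(t_{1},y_{1}),\ldots,(t_{M},y_{M})$ with
distinct $t_{i}$, and a number $\lambda$ such that
$|\theta_{i}-\lambda|\leq\varepsilon$ for all $i$ and $|\lambda|\leq\Xi$. Since
$|\theta_{i}|\geq1$, we have $\lambda\neq0$.

\subsection{Estimates}

Suppose, for a contradiction, that
\begin{equation}
\label{eq:assume}
|\Lambda|\leq(\Xi/\varepsilon)^{-q}.
\end{equation}
Let $\Phi$ be given by Lemma~\ref{lem:Phi}, and let $D'$ be its degree in $Y$.

For $w\neq v$, (\ref{eq:approx}) shows that at $(z,y)$ each monomial of $\Phi$ has
$w$-adic absolute value at most
\begin{equation}
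\label{eq:other}
e^{D'\tau_{w}}\,\|z\|_{w}^{\lo\Phi}\max\{1,\|z\|_{w}\}^{\wid\Phi}.
\end{equation}

At $v$, we use the entire function
$$
\varphi(u)=e^{-\Lambda u^{q}\lo\Phi}\,
\Phi\Bigl(e^{\Lambda u^{q}},
\bigl(e^{t_{i}\Lambda u^{q}}(\lambda+(\theta_{i}-\lambda)u)\bigr)_{i}\Bigr).
$$
By homogeneity,
\begin{equation}
\label{eq:atv}
\|\Phi(z,y)\|_{v}=e^{-D'(\sigma-\tau_{v})}\,\|z\|_{v}^{\lo\Phi}\,|\varphi(1)|^{\delta}.
\end{equation}
Again by homogeneity, $\varphi$ vanishes at $u=0$ at least to the order of $\Phi$.
On the circle $|u|=\Xi/\varepsilon$, (\ref{eq:assume}) gives
$|\varphi(u)|\leq|\Phi|_{1}e^{\wid\Phi}(2\Xi)^{D'}$. So Schwarz's lemma and parts
(a) and (b) of Lemma~\ref{lem:Phi} yield
$$
\log|\varphi(1)|\leq\log|\Phi|_{1}+\wid\Phi
+\bigl(T\log(2\varepsilon)+(L-1)S\log(2\Xi)\bigr)U+o(U).
$$

Since $\Phi(z,y)\in\bK^{*}$, we can combine this with (\ref{eq:other}) and
(\ref{eq:atv}) in the product formula. The terms involving the $\tau_{w}$ and
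$\lo\Phi$ cancel. Using $\delta\leq d$, we obtain
$$
TU\log8\leq d\log|\Phi|_{1}+d(h(z)+1)\wid\Phi+(L-1)SU(\tau+d\log2)+o(U).
$$
Now insert parts (c) and (d), divide by $SU$ and let $D\to\infty$. By
(\ref{eq:ST}), $T/S\geq(P-2L+1)/3$. Hence
\begin{equation}
\label{eq:key}
(P-2L+1)\log2\leq(L-1)(\tau+d\log2)+d\chi+\frac{dJ(h(z)+2)}{2N}.
\end{equation}

It remains to check that this is false. As $h(z)+2\leq3\Omega h^{*}$, the last term
is at most $3d/34$. Since $12\leq m<M^{2}$, (\ref{eq:sizes}) gives
$$
\chi-\log\beta+\tfrac{3}{34}\leq0.536\log M+1.185\leq0.59b-0.79.
$$
Also $\beta\leq(20d)^{L-1}(1+1/(20d))^{J}$, so
$d\log\beta\leq(L-1)d\log(20d)+J/20$. As $db\leq P/2$, (\ref{eq:key}) implies that
$$
(\log2-0.345)P\leq(L-1)\bigl(\tau+d\log(40d)+\log4+0.05\bigr)\leq(L-1)g\leq P/3.
$$
But $\log2-0.345>0.348$, a contradiction.

So (\ref{eq:assume}) is false, and by (\ref{eq:q}),
$$
\log|z-1|>-4c_{\delta}\Omega dbg\left(\frac{\tau}{\delta}+\log\frac1\varepsilon\right)-\log2.
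$$
The coefficient of $-\Omega dbg$ is at most $68(\tau+2.78)$ if $\delta=1$, and at
most $180(\tau+3.59)$ if $\delta=2$. Since $\Omega dbg\geq30$, this gives
$\log|z-1|>-F(\tau)\Omega b$, which is (\ref{eq:main}). \qed

\section{Proof of Theorem~\ref{thm:logs}}

For $x\in\bR^{n}$, put $\ell_{w}(x)=\sum_{i}x_{i}\log\|\alpha_{i}\|_{w}$. The
product formula gives $\sum_{w}\ell_{w}=0$.

\begin{lem}
\label{lem:count}
Let $z$ be $\alpha_{1}^{b_{1}}\cdots\alpha_{n}^{b_{n}}$ times a root of unity, and
write $\mathbf b=(b_{1},\ldots,b_{n})$. Let $K\subset\bR^{n}$ be bounded and
measurable, and let $(\sigma_{w})$ be a box with $\ell_{w}\leq\sigma_{w}$ on $K$
for all $w$. For each $N$ there is an $x_{0}\in\bR^{n}$ such that at least
$N\vol K$ pairs $(t,c)\in\{0,\ldots,(N-1)/N\}\times\bZ^{n}$ satisfy
$c-t\mathbf b\in x_{0}+K$. For each of them,
$(t,\alpha_{1}^{c_{1}}\cdots\alpha_{n}^{c_{n}})$ is an approximation for the box
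$(\sigma_{w}+\ell_{w}(x_{0}))$, which has the same size as $(\sigma_{w})$.
\end{lem}

\begin{proof}
The average number of pairs, for $x_{0}\in[0,1)^{n}$, is $N\vol K$. If
$y=\prod\alpha_{i}^{c_{i}}$, then
$\log\|y\|_{w}-t\log\|z\|_{w}=\ell_{w}(c-t\mathbf b)\leq\sigma_{w}+\ell_{w}(x_{0})$.
\end{proof}

If $K\subset[0,1)^{n}$, then each $t$ occurs in at most one pair. So part~(i) of
Proposition~\ref{prop:main} applies once we have such a $K$, and a box of size
$\sigma\leq\tau$, with $\vol K\geq e^{\sigma}/\Omega$.

\vspace{1.0mm}

\noindent
{\bf (i)} Take $K=\prod_{i}[0,1/A_{i})$ and
$\sigma_{w}=\sum_{i}A_{i}^{-1}\log^{+}\|\alpha_{i}\|_{w}$. Then
$\sigma=\sum H_{i}/A_{i}\leq n$ and $\vol K=e^{n}/\Omega$.

\vspace{1.0mm}

\noindent
{\bf (ii)} We treat the first $k$ coordinates as in (i). This adds at most $k$ to
the size of the box and divides the volume by $A_{1}\cdots A_{k}$. So it is enough
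to consider $k=0$.

For $x\in[0,1)^{n}$, put
$\ell_{w}^{+}(x)=\sum_{i}x_{i}\log^{+}\|\alpha_{i}\|_{w}$. Then
$\ell_{w}\leq\ell_{w}^{+}$, we have $\ell_{w}^{+}=0$ for $w\notin\cS$, and
$\sum_{w\in\cS}\ell_{w}^{+}(x)=\sum H_{i}x_{i}$. For
$\boldsymbol\sigma=(\sigma_{w})\in\bR_{\geq0}^{\cS}$, of size $\sigma$, let
$$
K(\boldsymbol\sigma)=\{x\in[0,1)^{n}:\ell_{w}^{+}(x)\leq\sigma_{w}\mbox{ for all }w\in\cS\}.
$$
Consider the measure $e^{-\sigma}\,dx\,d\boldsymbol\sigma$ on the set of pairs
$(x,\boldsymbol\sigma)$ with $x\in K(\boldsymbol\sigma)$. Its total mass is
$$
\int_{[0,1)^{n}}e^{-\sum H_{i}x_{i}}\,dx
=\prod_{i=1}^{n}\frac{1-e^{-H_{i}}}{H_{i}}\geq\frac{1}{A_{1}\cdots A_{n}}.
$$
Normalise it to be a probability measure. Then $\sigma$ is the sum of the $n+\nu$
independent random variables $\sigma_{w}-\ell_{w}^{+}(x)$ and $H_{i}x_{i}$. The
former are standard exponential variables. The latter are standard exponential
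variables conditioned to be less than $H_{i}$ (or zero, if $H_{i}=0$). So $\sigma$
is stochastically dominated by a gamma variable of mean $n+\nu$. The median of a
gamma variable is less than its mean \cite{CR}, so at least half of the mass lies
in the region $\sigma\leq n+\nu$.

The simplex $\{\boldsymbol\sigma:\sigma\leq n+\nu\}$ has volume
$(n+\nu)^{\nu}/\nu!$. It therefore contains a $\boldsymbol\sigma$ with
$$
e^{-\sigma}\vol K(\boldsymbol\sigma)
\geq\frac{\nu!}{2(n+\nu)^{\nu}A_{1}\cdots A_{n}},
$$
which is what we need.

\vspace{1.0mm}

For the last assertion of the Theorem, note that $\Omega\geq nA_{1}\cdots A_{n}$ in
both cases. Hence $dh(z)\leq B\sum A_{i}\leq B\Omega$. If $B\geq d$, the maximum in
(\ref{eq:main}) is at most $B$. If $B<d$, then (\ref{eq:liouville}) gives the
stronger bound $\log|z-1|\geq-2d\Omega$. \qed

\section{Proof of Theorem~\ref{thm:units}}

Let $\alpha_{1},\ldots,\alpha_{n}$ be a fundamental system of $\cS$-units. For
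these numbers, let $K_{0}$ be the set of $x\in\bR^{n}$ with $\ell_{v}(x)\leq n$ and
$\ell_{w}(x)\leq0$ for all $w\in\cS\setminus\{v\}$. The linear map
$x\mapsto(-\ell_{w}(x))_{w\in\cS\setminus\{v\}}$ has determinant $\pm R_{\cS}$, and
it takes $K_{0}$ onto $n$ times the standard simplex. Since
$n!\leq e\sqrt{n}\,(n/e)^{n}$,
$$
\vol K_{0}=\frac{n^{n}}{n!\,R_{\cS}}\geq\frac{e^{n}}{e\sqrt{n}\,R_{\cS}}.
$$

Apply Lemma~\ref{lem:count} to $\alpha_{1},\ldots,\alpha_{n},\gamma$ and
$K=K_{0}\times[0,1/A)$, treating the last coordinate as in part~(i) of the previous
section. The box has size $\sigma\leq n+1$, and we obtain at least
$Ne^{\sigma}/(e^{2}\sqrt{n}\,R_{\cS}A)$ pairs $(t,c)$. For a given $t$, the exponent
of $\gamma$ is determined. As the $\alpha_{i}$ are multiplicatively independent,
different pairs give different approximations. The Theorem now follows from
part~(ii) of Proposition~\ref{prop:main}. \qed

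\section{Proof of the Corollaries}

\subsection*{Corollary~\ref{cor:rational}}
We use Theorem~\ref{thm:logs}(ii) with $\bK=\bQ$, $\cS=\{\infty\}$ and
$A_{i}=a_{i}\log a_{i}/(a_{i}-1)$. Here $F(\tau)\leq70(\tau+3)(\tau+5.3)$.

\vspace{1.0mm}

\noindent
{\bf (i)} Take $k=0$, so that $\tau=n+1$ and $\Omega=2(n+1)A_{1}\cdots A_{n}$. The
result follows because $(n+1)(n+6.3)\leq(n+4)^{2}$.

\vspace{1.0mm}

\noindent
{\bf (ii)} Put $z=(x/y)^{r}a_{1}^{-m_{1}}\cdots a_{n}^{-m_{n}}$. Then $z\neq1$,
since $\xi$ is irrational. Apply the Theorem to these $n+1$ numbers with $k=1$,
using $A_{0}=\log\max\{x,y,3\}$ for $x/y$. We have $\tau=n+2$,
$\Omega=2e(n+1)A_{0}\cdots A_{n}$ and $B=r$. Hence
$$
\log|z-1|>-381(n+5)^{3}(6+\log r)A_{0}\cdots A_{n}.
$$
Now $\xi\geq1$, so $|\xi-x/y|\geq|x/(y\xi)-1|$. The last quantity either exceeds
$1/r$ or, by the mean value theorem, is at least $|z-1|/(er)$. Both cases give the
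stated bound. \qed

\subsection*{Corollary~\ref{cor:unit-eq}}
We may assume that $h(y)\geq h(x)$ and that $h(y)>0$. In particular, the unit rank
$n$ of $\bK$ satisfies $1\leq n\leq d-1$. Since $y$ is a unit, we can choose the
embedding $\bK\subset\bC$ so that $\log|y|\leq-h(y)$. Then $z=ax$ satisfies
$z\neq1$, $h(z)\leq h(y)+A$ and
$$
\log|z-1|=\log|by|\leq A-h(y).
$$

Apply Theorem~\ref{thm:units} with $\cS$ the set of archimedean places and
$$
\Omega=e^{2}d^{3/2}\log(ed)\max\{1,R_{\bK}\}A.
$$
Writing $\eta=h(y)/\Omega$, we obtain
$$
\eta\leq1+F(d)\bigl(6+\log d+\log(1+\eta)\bigr).
$$
As $F(d)\ll d^{3}\log2d$, it follows that $\eta\ll d^{3}(\log2d)^{2}$, with
effective absolute constants. \qed

\end{document}
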